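\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,array}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\newcommand\NMQC{\ensuremath{\mathsf{NMQC}_{\oplus}}}
\newcommand\ACC{\ensuremath{\mathsf{ACC}^0}}
\newcommand\AND{\ensuremath{\mathsf{AND}}}
\newcommand\OR{\ensuremath{\mathsf{OR}}}
\newcommand\MAJ{\ensuremath{\mathsf{MAJ}}}
\newcommand\SYM{\ensuremath{\mathsf{SYM}}}
\newcommand\THR{\ensuremath{\mathsf{THR}}}
\newcommand\Mod[1]{\ensuremath{\mathsf{Mod}_{#1}}}
\newcommand\E{\mathbb{E}}
\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\TT{\mathbb{T}}
\newcommand\ee{\mathrm{e}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\corr}{corr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{tworestatement}{Theorem~\ref{thm:two}}
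\newtheorem*{threerestatement}{Theorem~\ref{thm:three}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Superlinear Lower Bounds for Depth-Two Circuits\\
with Composite Modular Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A generalized $\Mod m$ gate tests whether a weighted sum of its inputs
lies in a prescribed set of residues modulo $m$.
It is a long-standing problem to find a polynomial-time computable
function that needs more than $O(n)$ gates in depth-two circuits of
generalized $\Mod 6$ gates.
We show that the trace of a product of about $\log n$ finite field
elements is such a function.
First, for every $m$ that is not a prime power, it needs
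$n^{1+\Omega_m(1)}$ gates in depth two. For $m=6$ the bound is
$\Omega(n^{\log 3}/\log^6 n)$, which exceeds $n^{1.58}$.
Second, a majority vote of symmetric or threshold functions of $\Mod m$
gates needs $n^{1+\log(m/(m-1))-o(1)}$ bottom gates to compute it.
Both proofs start from the observation of Osaki and Mori that
logarithmically many finite differences annihilate a weighted sum of
modular tests modulo one, up to a small error.
We take fewer differences, and use Ramsey's theorem to choose each of
them so that it removes a constant fraction of the tests and preserves
correlation with the target.
The same argument shows that bounded-error non-adaptive
measurement-based quantum computation with linear side-processing
needs $\Omega(n^2/\log^3 n)$ qubits for this function.
\end{abstract}

\section{Introduction}
Constant-depth circuits with modular gates are well understood when
the modulus is a prime power, thanks to Razborov and
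Smolensky~\cite{Raz87,Smo87}.
For other moduli, superpolynomial lower bounds are known for hard
functions in $\mathsf{NEXP}$ and in nondeterministic quasipolynomial
time~\cite{Wil14,MW18}.
For functions in $\mathsf P$, difficulties begin at depth two.

A \emph{generalized $\Mod m$ gate} has integer weights $a_1,\ldots,a_r$
and an accepting set $A\subseteq\Z/m\Z$. It outputs one when
$\sum_j a_jy_j\bmod m$ belongs to $A$.
Exponential lower bounds hold for depth-two circuits of these gates if
the top modulus is a prime power~\cite{BST90,KP97}, or if the top gate
only tests divisibility~\cite{KW95}.
When every gate may have its own accepting set, those arguments fail
already for $m=6$. See Caussinus~\cite{Cau96} and Chattopadhyay and
Wigderson~\cite{CW09} for discussions of this problem.
Two-party communication complexity gives a lower bound of $\Omega(n)$
gates, and to our knowledge no superlinear bound was known for any
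function in $\mathsf P$.

Torus polynomials, introduced by Bhrushundi, Hosseini, Lovett, and
Rao~\cite{BHLR19}, suggest working in $\TT=\mathbb R/\Z$.
Osaki and Mori~\cite{OM26} recently proved that a sum of $s$ parities
with arbitrary real weights is close, modulo one, to a polynomial of
degree $O(\log s)$. Their key step is a finite-difference identity for
modular tests. They used it to obtain upper bounds.
We use finite differences of such sums to obtain lower bounds.

We prove two circuit lower bounds for one function. Put
$K=\lceil\log n\rceil+2$ and $N=\lfloor n/K\rfloor$.
Read the first $NK$ input bits as $K$ elements of the field $\F_{2^N}$,
and define
\[
 f_n(x_1,\ldots,x_K)=\Tr(x_1x_2\cdots x_K)\in\{0,1\},
\]
where $\Tr$ is the trace to $\F_2$. The exponents below are expressed
in terms of
\[
 \gamma(q)=\log\frac{q}{q-1}\in(0,1],\qquad q\ge2.
\]

\paragraph{Depth-two modular circuits.}
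The first result answers the question above for every modulus that is
not a prime power, and it holds on average.

\begin{theorem}\label{thm:two}
Let $m=\prod_{i=1}^{\mu}p_i^{a_i}$, with distinct primes $p_i$ and
$\mu\ge2$. Set
\[
 q=\max_i\frac{m}{p_i^{a_i}},\qquad
 \rho=1+\max_i a_i(p_i^{a_i}-1).
\]
Every depth-two circuit of generalized $\Mod m$ gates that agrees with
$f_n$ on at least a $1/2+1/n$ fraction of inputs has
$\Omega_m\bigl(n^{1+\gamma(q)}/(\log n)^{\rho+3}\bigr)$ gates.
\end{theorem}

For $m=6$ we have $q=\rho=3$, and the bound is
$\Omega(n^{\log3}/\log^6n)$.

\paragraph{Depth-three circuits.}
With a smaller exponent, the second layer can consist of arbitrary
symmetric gates ($\SYM$) and threshold gates with unrestricted weights
($\THR$), and a majority gate can be placed above it.
Section~\ref{sec:prelim} gives the precise conventions.

\begin{theorem}\label{thm:three}
Fix $m\ge2$, and let $\log n\le t\le n/\log^4n$.
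Suppose that $f_n$ is computed by a depth-three circuit whose bottom
gates are generalized $\Mod m$, $\AND$, or $\OR$ gates, whose middle
gates are $\SYM$ or $\THR$ gates, and whose top gate is a $\MAJ$ gate
of weight at most $2^t$.
Then some middle gate has
\[
 \Omega_m\left(\frac{n}{\log^3n}\left(\frac nt\right)^{\gamma(m)}\right)
\]
distinct inputs.
\end{theorem}

A top gate of polynomial weight thus forces
$\Omega_m(n^{1+\gamma(m)}/\log^4n)$ bottom gates.
If instead all middle gates have fan-in at most
$n^{1+\gamma(m)-\epsilon}$, for a fixed $0<\epsilon<\gamma(m)$, the top
gate must have weight $2^{n^{\epsilon/\gamma(m)-o(1)}}$.
Corollary~\ref{cor:few} treats circuits of any depth with few gates
above the bottom layer.
Table~\ref{tab:bounds} lists some instances.

\begin{table}[t]
\centering
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}lcl@{}}
\toprule
Circuit class & Earlier bound & This work\\
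\midrule
$\Mod6\circ\Mod6$ & $n$ & $n^{\log3}\approx n^{1.585}$
 (Theorem~\ref{thm:two})\\
$\Mod{10}\circ\Mod{10}$ & $n$ & $n^{\log(5/2)}\approx n^{1.322}$
 (Theorem~\ref{thm:two})\\
$\MAJ\circ\SYM\circ\Mod2$, $\MAJ\circ\THR\circ\Mod2$ & $n$ & $n^2$
 (Theorem~\ref{thm:three})\\
$\MAJ\circ\SYM\circ\Mod6$, $\MAJ\circ\THR\circ\Mod6$ & $n$ &
 $n^{\log(12/5)}\approx n^{1.263}$ (Theorem~\ref{thm:three})\\
\bottomrule
\end{tabular}
\caption{Gate lower bounds for functions in $\mathsf P$, up to
polylogarithmic factors. Modular gates are generalized, and $\MAJ$
gates have polynomial weight. The middle column is the best bound we
know of, and comes from two-party communication complexity.}
\label{tab:bounds}
\end{table}

\paragraph{Proof ideas.}
Write $\ee(\theta)=\exp(2\pi i\theta)$.
Expanding a second-layer gate in a Fourier series shows that
$(-1)^{f_n}$ correlates with $\ee(\Phi)$, where
\[
 \Phi(x)=\sum_{j=1}^s\theta_jg_j(x)\pmod1
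\]
and the $g_j$ are the bottom gates.
Taking a difference in one block of the input means fixing that block
to two values $y\ne y'$ and subtracting.
By the Cauchy--Schwarz inequality, a suitable difference turns
correlation $\delta$ into correlation about $\delta^2$.
We can therefore afford somewhat fewer than $\log n$ differences.
The degree bound of~\cite{OM26} calls for about $\log s$ of them even
for parities, so by itself it says nothing once $s>n$.

We stop before $\Phi$ has vanished.
A difference removes the gate $g_j$ if $y$ and $y'$ contribute the same
residue to its linear form.
If each difference removes a $1/m$ fraction of the remaining gates,
then $s(1-1/m)^k$ gates survive $k$ differences.
The resulting function involves $2^k$ copies of each survivor, but all
copies depend on the remaining blocks through the same residues.
Fixing these residues costs $O_m(1)$ bits per survivor, with no factor
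$2^k$. Meanwhile the differences of $f_n$ still form Hadamard matrices
of order $2^N$. At least $\Omega_m(N)$ gates must therefore survive,
and taking $2^k$ close to $N$ gives the exponent $1+\gamma(m)$.

The difficulty is to find one pair $(y,y')$ that both preserves
correlation and removes many gates.
Averaging does not suffice, since the correlation becomes exponentially
small and may be carried by atypical pairs.
We color the pairs that fail the first requirement red and the other
pairs that fail the second requirement blue.
Cauchy--Schwarz excludes large red cliques, and the counting argument
behind the Plotkin bound excludes even small blue cliques.
Ramsey's theorem then supplies an uncolored pair.

When the top gate is modular, $\Phi$ splits into parts whose weights
have prime-power denominators.
For the part with denominator $p^a$, the identity of Osaki and Mori
lets us ignore residues modulo $p^a$, provided that a gate is hit by
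constantly many differences instead of one.
This replaces $m$ by $m/p^a$ and gives Theorem~\ref{thm:two}.

\paragraph{Application to quantum computation.}
Weighted sums of parities modulo one also describe non-adaptive
measurement-based quantum computation with linear side-processing,
$\NMQC$. Each parity corresponds to a qubit.
Our correlation bound shows that $f_n$ needs $\Omega(n^2/\log^3n)$
qubits in this model at error $1/4$, and $n^{2-o(1)}$ qubits even at
advantage $2^{-n^{o(1)}}$.

\paragraph{Organization.}
Earlier work is discussed in Section~\ref{sec:related}, and
Section~\ref{sec:prelim} fixes notation.
Section~\ref{sec:differences} studies differences of a single modular
test. Section~\ref{sec:correlation} proves the correlation bound.
Section~\ref{sec:circuits} derives the circuit lower bounds, and
Section~\ref{sec:quantum} derives the qubit lower bound.
Section~\ref{sec:conclusion} describes what remains open.

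\section{Related work}
\label{sec:related}
\paragraph{Modular circuits of small depth.}
Besides the depth-two results cited above, Grolmusz and
Tardos~\cite{GT00} studied circuits with a prime modulus at the top.
Chattopadhyay and Wigderson~\cite{CW09} and Chattopadhyay and
Lovett~\cite{CL11} proved exponential lower bounds for
$\MAJ\circ\AND\circ\Mod m$ circuits with generalized bottom gates.
Their results are much stronger than Theorem~\ref{thm:three} for
$\AND$ gates in the middle layer, but do not cover modular or majority
gates there.
For modular circuits of any constant depth, Chattopadhyay, Goyal,
Pudl\'ak, and Th\'erien~\cite{CGPT06} proved linear lower bounds on
gates and slightly superlinear lower bounds on wires.

\paragraph{Multiparty communication.}
Repeated use of Cauchy--Schwarz over blocks is the method of Babai,
Nisan, and Szegedy~\cite{BNS92}, as developed
in~\cite{CT93,Raz00,VW08}.
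H{\aa}stad and Goldmann~\cite{HG91} applied it to depth-three circuits
of small bottom fan-in.
The fact that a gate drops out when one block matches a reference value
underlies the protocols of Grolmusz~\cite{Gro94} and of Chattopadhyay
and Saks~\cite{CS14}.
In our setting, such a protocol for $k$ players has cost roughly
$s(1-1/m)^k$, while the discrepancy method gives lower bounds of at
most roughly $n/2^k$. Comparing the two yields nothing superlinear.
We avoid the loss of $2^k$ by choosing the differences according to the
circuit and paying for the surviving gates afterwards.

\paragraph{Torus polynomials.}
Osaki and Mori~\cite{OM26} expand a function into modular tests, give
the tests real weights modulo one, and control each test by finite
differences. We take this viewpoint from them, together with
Lemma~\ref{lem:nilpotent}.
Krishan and Sarma~\cite{KS26} proposed a different route from torus
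polynomials to lower bounds for modular circuits, based on degree
conjectures for the AND function. Two of these conjectures are refuted
in~\cite{OM26}. Our argument needs no torus degree lower bound.

\paragraph{Threshold gates at the bottom.}
Kane and Williams~\cite{KW16} proved gate lower bounds of
$n^{3/2-o(1)}$ for threshold circuits of depth two and three.
Chen, Tal, and Wang~\cite{CTW26} reached $n^{5/2-\epsilon}$ in depth
two for a function in $\mathsf E^{\mathsf{NP}}$.
The argument of Kane and Williams uses the fact that random
restrictions make most threshold gates constant. Modular gates do not
have this property.

\section{Preliminaries}
\label{sec:prelim}
\subsection{Notation}
Logarithms are binary, $[r]=\{1,\ldots,r\}$, and expectations over
finite sets are uniform.
Asymptotic statements are for sufficiently large $n$.
We abbreviate $\F_{2^N}$ to $\F$ and identify it with $\{0,1\}^N$
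through a polynomial basis. Such a basis can be found deterministically
in polynomial time~\cite{Sho90}, so $(f_n)$ is in $\mathsf P$.

The function $f_n$ ignores its last $n-NK$ input bits.
By averaging, we may fix those bits without reducing the agreement of
a given computation with $f_n$.
We assume that this has been done, so that an input is a tuple of
\emph{blocks} $x=(x_1,\ldots,x_K)\in\F^K$.

\subsection{Circuit classes}
Modular gates are always generalized, and fan-in is unbounded.
A \emph{bottom gate} reads only input literals.
If an input bit feeds a higher gate directly, we route it through a
one-input bottom gate and count that gate. This adds at most $n$ gates.

\begin{definition}[Upper gates]
A $\SYM$ gate computes an arbitrary Boolean function of
$\sum_ja_jy_j$, where the $a_j$ are integers with $|a_j|\le n$.
A $\THR$ gate outputs one when $a_0+\sum_ja_jy_j\ge0$, where the
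coefficients are arbitrary reals.
A $\MAJ$ gate of \emph{weight} $W$ is a $\THR$ gate with integer
coefficients satisfying $|a_0|+\sum_j|a_j|=W$.
\end{definition}

For $n\ge m$, generalized $\Mod m$ gates are $\SYM$ gates, as are
$\AND$ and $\OR$ gates. We use two classical facts.

\begin{fact}[\cite{Mur71}]\label{fact:weights}
A $\THR$ gate on $r\ge2$ inputs has an equivalent description with
integer coefficients of absolute value $2^{O(r\log r)}$.
\end{fact}

\begin{fact}[\cite{ES35}]\label{fact:ramsey}
Let $M,T\ge2$. If the edges of a complete graph on at least
$\binom{M+T-2}{T-1}$ vertices are colored red and blue, there is a red
clique of size $M$ or a blue clique of size $T$.
In particular, $M^{T-1}$ vertices suffice.
\end{fact}

\subsection{Differences and correlation}
\begin{definition}[Block difference]
For $\tau\colon\F^K\to\TT$, $i\in[K]$, and $y,y'\in\F$, let
\[
 \Delta_i^{y,y'}\tau
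 =\tau|_{x_i=y}-\tau|_{x_i=y'}.
\]
\end{definition}
The result is a function of the other blocks.
Differences are additive, and differences in distinct blocks commute.

\begin{definition}[Correlation]
For $\Phi\colon\F^K\to\TT$, let
\[
 \corr(\Phi)=\left|\E_{x\in\F^K}
 \bigl[(-1)^{\Tr(x_1\cdots x_K)}\ee(\Phi(x))\bigr]\right|.
\]
\end{definition}

\section{Differences of modular tests}
\label{sec:differences}
We need two properties of a weighted gate: it depends on each block
through a short label, and it vanishes after a few suitable
differences.

\begin{definition}[Term]\label{def:term}
A function $\tau\colon\F^K\to\TT$ is a \emph{$(q,\rho,w)$-term} if
there are maps $\lambda_i\colon\F\to[w]$ and
$\kappa_i\colon\F\to[q]$, for $i\in[K]$, with the following properties.
\begin{enumerate}
\item The value $\tau(x)$ is determined by the \emph{labels}
$\lambda_1(x_1),\ldots,\lambda_K(x_K)$.
\item Say that $\Delta_i^{y,y'}$ \emph{hits} $\tau$ if
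$\kappa_i(y)=\kappa_i(y')$. Applying to $\tau$ any $\rho$ differences
in distinct blocks, all of which hit $\tau$, gives the zero function.
\end{enumerate}
\end{definition}
A term remains a term when any of its three parameters is increased.
The next identity comes from the proof of the prime-power
representation lemma in~\cite[Section~4]{OM26}. We include the short
argument.

\begin{lemma}[Prime-power differences]\label{lem:nilpotent}
Let $u=p^a$ be a prime power, and let $V$ be an endomorphism of an
abelian group with $V^u=I$. For every $b\ge1$,
\[
 (V-I)^{b(u-1)+1}\in p^b\,\Z[V].
\]
\end{lemma}
\begin{proof}
Put $D=V-I$. Expanding $(I+D)^u=I$ gives
$D^u=-\sum_{j=1}^{u-1}\binom ujD^j$.
Each binomial coefficient in this sum is a multiple of $p$.
Hence $D\cdot D^{u-1}=D\cdot pB$ for some $B\in\Z[V]$.
Applying this $b$ times gives $D\cdot D^{b(u-1)}=p^bDB^b$.
\end{proof}

\begin{lemma}[Weighted gates are terms]\label{lem:terms}
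Let $m\ge2$, and let $g$ be a bottom gate.
\begin{enumerate}
\item If $g$ is a generalized $\Mod m$, $\AND$, or $\OR$ gate and
$\theta\in\mathbb R$, then $\theta g$ is an $(m,1,m)$-term.
\item If $g$ is a generalized $\Mod m$ gate, $m=qp^a$ with $p$ prime
and $a\ge1$, and $\theta\in p^{-a}\Z$, then $\theta g$ is a
$(q,\,a(p^a-1)+1,\,m)$-term.
\end{enumerate}
\end{lemma}
\begin{proof}
For an $\AND$ or $\OR$ gate, let $\lambda_i=\kappa_i$ record the value
of the gate restricted to its literals in block $i$.
A modular gate has the form
\[
 \theta g(x)=h\bigl(L_1(x_1)+\cdots+L_K(x_K)\bigr),
\]
where $L_i\colon\F\to\Z/m\Z$ and $h\colon\Z/m\Z\to\TT$ takes values in
$\{0,\theta\}$. Let $\lambda_i=\kappa_i=L_i$.
In both cases a single hit gives zero, which proves the first claim.

For the second claim, keep $\lambda_i=L_i$ and let
$\kappa_i=L_i\bmod q$.
Let $U$ be the shift $(Uh)(z)=h(z+1)$ on functions $\Z/m\Z\to\TT$.
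For a set $J$ of blocks, applying $\Delta_i^{y_i,y_i'}$ for all
$i\in J$ turns $\theta g$ into
\[
 \Biggl(\prod_{i\in J}\bigl(U^{L_i(y_i)}-U^{L_i(y_i')}\bigr)h\Biggr)
 \Biggl(\sum_{i\notin J}L_i(x_i)\Biggr).
\]
If the difference in block $i$ is a hit, its two exponents are
congruent modulo $q$. The corresponding factor is then a multiple of
$V-I$ in $\Z[U]$, where $V=U^q$.
We have $V^{p^a}=I$, so by Lemma~\ref{lem:nilpotent} a product of
$a(p^a-1)+1$ such factors lies in $p^a\Z[U]$.
It annihilates $h$, because $p^ah=0$.
\end{proof}

\section{Correlation bounds from differences}
\label{sec:correlation}
We first show how to choose one difference. In the application, $Z$ is
the set of assignments to the blocks that have not yet been used.

\begin{lemma}[Choosing a pair]\label{lem:pair}
Let $X$ and $Z$ be nonempty finite sets, and let
$G\colon X\times Z\to\mathbb C$ satisfy $|G|=1$ everywhere and
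$|\E G|\ge\delta>0$.
For $j\in[s]$, let $\kappa_j\colon X\to[q]$ and $\omega_j\ge0$.
If $T\ge2$ is an integer and $|X|\ge(3/\delta)^{2T}$, there are
distinct $y,y'\in X$ such that
\begin{align}
 \Bigl|\E_z\bigl[G(y,z)\overline{G(y',z)}\bigr]\Bigr|
 &\ge\frac{\delta^2}{8},\label{eq:pair-correlation}\\
 \sum_{j:\,\kappa_j(y)=\kappa_j(y')}\omega_j
 &\ge\left(\frac1q-\frac1T\right)\sum_{j=1}^s\omega_j.
 \label{eq:pair-hits}
\end{align}
\end{lemma}
\begin{proof}
Multiplying $G$ by a constant of modulus one, we may assume that
$\E G$ is real and at least $\delta$.
Put $v_y=G(y,\cdot)$. These are unit vectors for the inner product
$\langle v,v'\rangle=\E_z[v(z)\overline{v'(z)}]$. Let
\[
 Y=\{y\in X:\operatorname{Re}\langle v_y,1\rangle\ge\delta/2\},
 \qquad M=\lceil8/\delta^2\rceil\le9/\delta^2.
\]
Since $\operatorname{Re}\langle v_y,1\rangle\le1$ for every $y$,
\[
 |Y|\ge\frac\delta2|X|
 \ge\frac\delta2\left(\frac9{\delta^2}\right)^T\ge M^{T-1}.
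\]
Color a pair of distinct elements of $Y$ red if
$\operatorname{Re}\langle v_y,v_{y'}\rangle<\delta^2/8$.
Color it blue if it is not red and violates \eqref{eq:pair-hits}.

A red clique $Y'$ of size $M$ would satisfy
\[
 \frac{M^2\delta^2}{4}
 \le\Biggl\|\sum_{y\in Y'}v_y\Biggr\|^2
 <M+\frac{M^2\delta^2}{8}
 \le\frac{M^2\delta^2}{4},
\]
where the first inequality follows by taking the inner product with
the constant function $1$. Hence there is no such clique.

Now take any $T$ elements of $Y$.
For each $j$, at least $T^2/q-T$ ordered pairs of distinct elements
have the same value under $\kappa_j$, by convexity.
There are fewer than $T^2$ such ordered pairs in all, so a random one
has the same value with probability at least $1/q-1/T$.
Summing with weights $\omega_j$ shows that some pair satisfies
\eqref{eq:pair-hits}. Hence there is no blue clique of size $T$.

By Fact~\ref{fact:ramsey}, some pair is uncolored.
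It satisfies both \eqref{eq:pair-correlation} and
\eqref{eq:pair-hits}.
\end{proof}

The terms that survive all differences are handled by Lindsey's lemma,
in the following form.

\begin{lemma}[Few remaining terms]\label{lem:few}
Let $k\le K-2$ and $c\in\F\setminus\{0\}$.
Let $\Psi(x_{k+1},\ldots,x_K)$ be a sum of $r$ torus-valued functions,
each of which depends on every block only through a label in $[w]$.
Then
\[
 \Bigl|\E\bigl[(-1)^{\Tr(cx_{k+1}\cdots x_K)}\ee(\Psi)\bigr]\Bigr|
 \le w^r2^{-N/2}+K2^{-N}.
\]
\end{lemma}
\begin{proof}
The probability that one of $x_{k+1},\ldots,x_{K-2}$ is zero is at most
$K2^{-N}$. Fix nonzero values for these blocks, and let $c'\ne0$ be
their product with $c$.
The matrix $H(x,y)=(-1)^{\Tr(c'xy)}$, indexed by $\F\times\F$, has
orthogonal rows and therefore operator norm $2^{N/2}$.

Partition $\F$ into classes $A_\alpha$ according to the $r$ labels in
block $K-1$, and into classes $B_\beta$ according to the $r$ labels in
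block $K$. Each partition has at most $w^r$ classes, and $\Psi$ is
constant on every $A_\alpha\times B_\beta$. By Cauchy--Schwarz,
\[
 \Biggl|\sum_{x,y}H(x,y)\ee(\Psi)\Biggr|
 \le2^{N/2}\sum_{\alpha,\beta}\sqrt{|A_\alpha||B_\beta|}
 \le2^{N/2}w^r2^N.
\]
Dividing by $2^{2N}$ proves the claim.
\end{proof}

\begin{proposition}\label{prop:correlation}
Let $q,w\ge2$ and $\rho\ge1$, and suppose that $1\le k\le K-2$ and
$K\le2^{N/2}$.
If $\Phi$ is a sum of $s$ $(q,\rho,w)$-terms and
\begin{equation}\label{eq:size}
 12\,(4k)^{\rho-1}\,2^{-\gamma(q)k}\,s\log w\le N,
\end{equation}
then $\corr(\Phi)<8\cdot2^{-N/(4k2^k)}$.
\end{proposition}
\begin{proof}
Write $\Phi=\tau_1+\cdots+\tau_s$, and put
\[
 T=4k,\qquad
 \delta_i=8\cdot2^{-2^iN/(T2^k)}\quad(0\le i\le k).
\]
Then $\delta_i=\delta_{i-1}^2/8$.
Suppose for a contradiction that $\corr(\Phi)\ge\delta_0$.
The argument has three steps.

\paragraph{Choosing the differences.}
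We choose pairs $y_i\ne y_i'$ for $i=1,\ldots,k$ in order, and write
$\Delta_i=\Delta_i^{y_i,y_i'}$.
Let $c_0=1$ and $c_i=c_{i-1}(y_i-y_i')$, so that $c_i\ne0$. Define
\[
 G_i(x_{i+1},\ldots,x_K)
 =(-1)^{\Tr(c_ix_{i+1}\cdots x_K)}\,
  \ee(\Delta_i\cdots\Delta_1\Phi).
\]
The trace is additive, so
\[
 G_i=G_{i-1}(y_i,\cdot)\,\overline{G_{i-1}(y_i',\cdot)}.
\]
We maintain the inequality $|\E G_i|\ge\delta_i$, which holds for
$i=0$.

Let $r_j(i)$ count the differences among $\Delta_1,\ldots,\Delta_i$
that hit $\tau_j$. Give $\tau_j$ the weight
\[
 \omega_j(i)=
 \begin{cases}
  T^{-r_j(i)},&r_j(i)<\rho,\\
  0,&r_j(i)\ge\rho,
 \end{cases}
\]
and let $W_i=\sum_j\omega_j(i)$. Thus $W_0=s$.
At step $i$, apply Lemma~\ref{lem:pair} to $G_{i-1}$ with $X=\F$,
$\delta=\delta_{i-1}$, the weights $\omega_j(i-1)$, and the maps that
define hits on the terms $\tau_j$ in block $i$.
Its size hypothesis holds because
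\[
 (3/\delta_{i-1})^{2T}\le2^{2^iN/2^k}\le2^N.
\]
Let $(y_i,y_i')$ be the resulting pair.
By \eqref{eq:pair-correlation}, $|\E G_i|\ge\delta_i$.

\paragraph{Counting the survivors.}
A hit multiplies the weight of a term by at most $1/T$.
Therefore \eqref{eq:pair-hits} gives
\begin{align*}
 W_i&\le\left(1-\Bigl(1-\frac1T\Bigr)\Bigl(\frac1q-\frac1T\Bigr)\right)
        W_{i-1}\\
 &\le\left(1-\frac1q+\frac2T\right)W_{i-1}
 \le\left(1-\frac1q\right)\left(1+\frac1k\right)W_{i-1},
\end{align*}
where the last step uses $q\ge2$ and $T=4k$.
It follows that $W_k\le3s2^{-\gamma(q)k}$.
Let $r$ be the number of terms with $r_j(k)<\rho$.
Each has weight at least $T^{-(\rho-1)}$, so by \eqref{eq:size},
\[
 r\le T^{\rho-1}W_k\le\frac{N}{4\log w}.
\]

\paragraph{Comparing the two bounds.}
If $r_j(k)\ge\rho$, then $\Delta_k\cdots\Delta_1\tau_j=0$ by
Definition~\ref{def:term}.
For each of the other $r$ terms, $\Delta_k\cdots\Delta_1\tau_j$ depends
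on the blocks $k+1,\ldots,K$ only through the original labels of
$\tau_j$. Lemma~\ref{lem:few} now gives
\[
 |\E G_k|\le2^{N/4}2^{-N/2}+K2^{-N}\le2\cdot2^{-N/4}.
\]
On the other hand,
$|\E G_k|\ge\delta_k=8\cdot2^{-N/(4k)}\ge8\cdot2^{-N/4}$.
This is a contradiction.
\end{proof}

Choosing $k$ as large as the correlation permits gives the form that
we apply to circuits.

\begin{theorem}[Correlation bound]\label{thm:correlation}
Fix $q,w\ge2$ and $\rho\ge1$, and let $1\le t\le n/\log^3n$.
If $\Phi$ is a sum of $s$ $(q,\rho,w)$-terms and
$\corr(\Phi)\ge2^{-t}$, then
\[
 s=\Omega_{q,\rho,w}\left(
 \frac{n}{(\log n)^{\rho+2}}\left(\frac nt\right)^{\gamma(q)}\right).
\]
\end{theorem}
\begin{proof}
Recall that $N=\Theta(n/\log n)$, and set
\[
 k=\left\lfloor\log\frac{N}{16t\log N}\right\rfloor.
\]
For large $n$ we have $1\le k\le\log N\le K-2$ and $K\le2^{N/2}$.
Moreover, $4k2^k\le N/(4t)$, so
\[
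 8\cdot2^{-N/(4k2^k)}\le2^{3-4t}\le2^{-t}.
\]
By Proposition~\ref{prop:correlation}, condition \eqref{eq:size} must
fail. Since $2^k>N/(32t\log N)$, we obtain
\[
 s>\frac{N}{12(4\log N)^{\rho-1}\log w}
   \left(\frac{N}{32t\log N}\right)^{\gamma(q)}.
\]
The stated bound follows because $\gamma(q)\le1$.
\end{proof}

\section{From modular circuits to sums of terms}
\label{sec:circuits}
We start with depth two, where the weights are rational and the second
part of Lemma~\ref{lem:terms} applies.

\begin{tworestatement}[Restated]
Let $m=\prod_{i=1}^{\mu}p_i^{a_i}$, with distinct primes $p_i$ and
$\mu\ge2$. Set $q=\max_i m/p_i^{a_i}$ and
$\rho=1+\max_i a_i(p_i^{a_i}-1)$.
Every depth-two circuit of generalized $\Mod m$ gates that agrees with
$f_n$ on at least a $1/2+1/n$ fraction of inputs has
$\Omega_m\bigl(n^{1+\gamma(q)}/(\log n)^{\rho+3}\bigr)$ gates.
\end{tworestatement}
\begin{proof}
Let $C$ be such a circuit, with bottom gates $g_1,\ldots,g_s$.
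There are integers $d_j$ and a function
$\varphi\colon\Z/m\Z\to\{\pm1\}$ such that
\[
 (-1)^{C(x)}=\varphi(z(x)),\qquad z(x)=\sum_{j=1}^sd_jg_j(x).
\]
Expand $\varphi(z)=\sum_{b=0}^{m-1}\widehat\varphi(b)\ee(bz/m)$.
Parseval's identity gives $\sum_b|\widehat\varphi(b)|\le\sqrt m$.
Since $\E[(-1)^{f_n+C}]\ge2/n$, there is a $b$ such that $\Phi=bz/m$
satisfies
\[
 \corr(\Phi)\ge\frac{2}{n\sqrt m}\ge n^{-2}.
\]
By partial fractions, there are integers $b_i$ with
$b/m=\sum_ib_i/p_i^{a_i}$. Thus
\[
 \Phi=\sum_{j=1}^s\sum_{i=1}^{\mu}\frac{b_id_j}{p_i^{a_i}}\,g_j.
\]
By Lemma~\ref{lem:terms}, each of the $\mu s$ summands is a
$(q,\rho,m)$-term. Also $q\ge2$, because $\mu\ge2$.
Theorem~\ref{thm:correlation} with $t=2\log n$ gives the result.
\end{proof}

Symmetric and threshold gates have Fourier expansions of polynomial
total weight. This is standard, and we record the form we need.

\begin{lemma}[Expansion of an upper gate]\label{lem:expansion}
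For large $n$, every $\SYM$ or $\THR$ gate $h$ with at most $n^2$
inputs can be written as a finite sum
\[
 h(y)=\sum_\nu c_\nu\,\ee\Biggl(\sum_j\theta_{\nu,j}y_j\Biggr),
 \qquad\theta_{\nu,j}\in\mathbb R,\qquad\sum_\nu|c_\nu|\le n^3.
\]
\end{lemma}
\begin{proof}
The gate is a function of an integer sum $z=\sum_ja_jy_j$.
Put $Q=1+2\sum_j|a_j|$. Then $z$ is determined by its residue modulo
$Q$, and we expand the gate in the characters of $\Z/Q\Z$.
For a $\SYM$ gate, $Q\le2n^3+1$, and the coefficients have absolute sum
at most $\sqrt Q$.
For a $\THR$ gate, Fact~\ref{fact:weights} lets us assume that
$\log Q=O(n^2\log n)$.
The accepted residues form an interval. Its Fourier coefficient at
frequency $b$, where $0<|b|<Q/2$, has modulus at most $1/(2|b|)$.
The absolute sum is therefore $O(\log Q)$, which is at most $n^3$.
\end{proof}

\begin{threerestatement}[Restated]
Fix $m\ge2$, and let $\log n\le t\le n/\log^4n$.
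Suppose that $f_n$ is computed by a depth-three circuit whose bottom
gates are generalized $\Mod m$, $\AND$, or $\OR$ gates, whose middle
gates are $\SYM$ or $\THR$ gates, and whose top gate is a $\MAJ$ gate
of weight at most $2^t$.
Then some middle gate has
$\Omega_m\bigl(n(n/t)^{\gamma(m)}/\log^3n\bigr)$ distinct inputs.
\end{threerestatement}
\begin{proof}
Let $s$ be the largest number of distinct inputs of a middle gate.
We may assume that $s\le n^2$, since otherwise the bound holds.
We use the discriminator argument of Hajnal et al.~\cite{HMPST93}.
If the middle gates are $h_l$ and the top gate tests
$a_0+\sum_la_lh_l\ge0$, then
\[
 (2f_n(x)-1)\Biggl(2a_0+1+2\sum_la_lh_l(x)\Biggr)\ge1
 \qquad\forall x\in\F^K.
\]
By Lemma~\ref{lem:expansion}, the second factor is a linear combination
of functions $\ee(\Phi)$, where each $\Phi$ is a real-weighted sum of
at most $s$ bottom gates. The coefficients have absolute sum at most
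$(2^{t+1}+1)n^3\le2^{6t}$.
Taking expectations shows that one such $\Phi$ has
$\corr(\Phi)\ge2^{-6t}$.
Its summands are $(m,1,m)$-terms by Lemma~\ref{lem:terms}.
Apply Theorem~\ref{thm:correlation} with $6t$ in place of $t$.
\end{proof}

The depth restriction can be replaced by a bound on the number of
upper gates.

\begin{corollary}\label{cor:few}
Fix $m\ge2$, and let $1\le t\le n/\log^5n$.
Suppose that $f_n$ is computed by a circuit of any depth with $s$
bottom gates of the kinds in Theorem~\ref{thm:three} and $t$ other
gates, each a $\SYM$ or $\THR$ gate. Then
\[
 s=\Omega_m\bigl(n(n/t)^{\gamma(m)}/\log^4n\bigr).
\]
\end{corollary}
\begin{proof}
Again assume that $s\le n^2$. A single bottom gate at the output can be
covered by an identity gate, so we may also assume that the output is
an upper gate.
For $\sigma\in\{0,1\}^t$, replace every wire leaving upper gate $l$ by
the constant $\sigma_l$, for all $l\in[t]$.
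Let $h_{\sigma,l}(x)$ indicate that gate $l$ then outputs $\sigma_l$.
This is a $\SYM$ or $\THR$ function of the bottom gates.
By induction in topological order, $\prod_lh_{\sigma,l}(x)=1$ exactly
when $\sigma$ lists the true values of the upper gates on $x$.
So $f_n$ is a sum of at most $2^t$ such products.

Expand each factor by Lemma~\ref{lem:expansion}.
This writes $(-1)^{f_n}=1-2f_n$ as a combination of functions
$\ee(\Phi)$, with each $\Phi$ a real-weighted sum of the $s$ bottom
gates. The coefficients have absolute sum at most
$1+2(2n^3)^t\le2^{5t\log n}$.
Multiplying by $(-1)^{f_n}$ and averaging gives a $\Phi$ with
$\corr(\Phi)\ge2^{-5t\log n}$.
Lemma~\ref{lem:terms} and Theorem~\ref{thm:correlation} finish the
proof.
\end{proof}

\section{Application to quantum computation}
\label{sec:quantum}
An $\NMQC$ computation measures each qubit of a fixed state in one of
two ways, as selected by a fixed parity of the input bits.
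It outputs the parity of the measurement outcomes.
We use the following consequence of the work of Werner and
Wolf~\cite{WW01}, Hoban et al.~\cite{HCLB11}, and Mori~\cite{Mor18}.
It is stated in~\cite[Section~7.1]{OM26}.

\begin{fact}\label{fact:nmqc}
If an $\NMQC$ computation on $r$ qubits computes a Boolean function $f$
with average error at most $\epsilon$ on uniform inputs, then there are
parity functions $g_1,\ldots,g_r$ and reals $\alpha_0,\ldots,\alpha_r$
such that $P=\alpha_0+\sum_{j=1}^r\alpha_j(-1)^{g_j}$ satisfies
\[
 \E_x\bigl[\sin^2\bigl(\pi(f(x)/2-P(x))\bigr)\bigr]\le\epsilon.
\]
\end{fact}

\begin{corollary}\label{cor:nmqc}
Let $1\le t\le n/\log^3n$.
Every $\NMQC$ computation of $f_n$ with average error at most
$1/2-2^{-t}$ on uniform inputs uses $\Omega(n^2/(t\log^3n))$ qubits.
\end{corollary}
\begin{proof}
Take $P$ from Fact~\ref{fact:nmqc}. Since
\[
 \sin^2\bigl(\pi(f_n/2-P)\bigr)
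 =\frac{1-(-1)^{f_n}\cos(2\pi P)}{2},
\]
we have $\corr(P)\ge2^{1-t}$.
Up to an additive constant, which does not affect correlation, $P$
equals $\sum_j(-2\alpha_j)g_j$.
This is a sum of $r$ $(2,1,2)$-terms by Lemma~\ref{lem:terms}.
Theorem~\ref{thm:correlation} applies with $\gamma(2)=1$.
\end{proof}

The bound also holds when shared randomness selects the parities and
the measurements, since one can fix the best random choice.

\section{Conclusion}
\label{sec:conclusion}
One polynomial-time computable function needs $n^{1+\Omega_m(1)}$ gates
in depth-two circuits of generalized $\Mod m$ gates, and also in
depth-three circuits with a majority gate at the top.
The proof passes to a weighted sum of bottom gates modulo one and takes
almost $\log n$ differences, each chosen to remove a fixed fraction of
the gates.

Our bounds are polynomial, and the method does not exceed $n^2$,
because each difference squares the correlation.
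Superpolynomial lower bounds for $\Mod6\circ\Mod6$ circuits computing a
function in $\mathsf P$ remain open.
We also obtain no superlinear bound for three layers of $\Mod6$ gates
when the middle layer has linearly many gates.
Boneh et al.~\cite{BIPSW18} have proposed pseudorandom functions of
depth three with alternating moduli, which suggests that this case may
require a different kind of argument.

\section*{AI disclosure}
The arguments and the text of this paper were produced by an AI system.

\end{document}
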